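\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\newcommand{\sB}{{\mathcal B}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
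\newcommand{\bS}{{\bf S}}
\newcommand{\bX}{{\bf X}}
\newcommand{\Lines}{{\rm Lines}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}

\title[Recognizing the space of lines on a hyperquadric]{Recognizing the space of lines on a hyperquadric by its topology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all compact K\"ahler manifolds homeomorphic to the rational homogeneous space $\Lines(\Q^n)$ of lines on the hyperquadric of dimension $n \geq 5$. For $n \geq 6$, such a manifold is biholomorphic to $\Lines(\Q^n)$. For $n=5$, there are exactly two of them: $\Lines(\Q^5)$ and the ${\rm G}_2$-horospherical manifold of Picard number 1. This extends the theorems of Hirzebruch--Kodaira and Brieskorn to the homogeneous contact manifolds of the orthogonal groups, and shows that the known results on their deformations hold for topological reasons. The proof recovers the variety of minimal rational tangents from the cohomology ring and the Pontryagin classes, by applying the Hodge--Riemann relations to chains of two lines.
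\end{abstract}

\maketitle

\section{Introduction}\label{s.I}

All varieties are defined over the complex numbers. For a vector space $T$, the points of $\BP T$ are the 1-dimensional subspaces of $T$, and $\widehat{Z} \subset T$ denotes the affine cone over a subvariety $Z \subset \BP T$.

Let $\Lines(\Q^n)$, $n \geq 5$, be the variety of lines on the smooth hyperquadric $\Q^n \subset \BP^{n+1}$. It is a Fano manifold of Picard number 1, dimension $2n-3$ and index $n-1$, and it is the homogeneous contact manifold of ${\rm SO}(n+2)$. For $n=5$ it has a non-homogeneous companion, the ${\rm G}_2$-horospherical manifold $\bX$ of Pasquier's list \cite{Pa}. If $v_1$ and $v_2$ are highest weight vectors of the two fundamental representations of ${\rm G}_2$, then $\bX \subset \BP^{20}$ is the closure of the orbit of $[v_1+v_2]$. The deformations of these manifolds in projective families are known.

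\begin{theorem}\label{t.known}
Let $X$ be the central fiber of a smooth projective family over the disc whose other fibers are biregular to $\Lines(\Q^n)$.
\begin{itemize}
\item[(i)] If $n \geq 6$, then $X \cong \Lines(\Q^n)$.
\item[(ii)] If $n=5$, then $X \cong \Lines(\Q^5)$ or $X \cong \bX$, and both cases occur.
\end{itemize}
\end{theorem}

Part (i) is from \cite{Hw97} and \cite{HM02}. In (ii), the family with central fiber $\bX$ was found by Pasquier and Perrin \cite{PP}, and the classification is due to Hwang and Li \cite{HL22}.

For projective spaces and hyperquadrics, much more than deformation rigidity is true. A compact K\"ahler manifold which is merely {\em homeomorphic} to $\BP^n$ is biholomorphic to it, by Hirzebruch--Kodaira \cite{HK} and Yau \cite{Ya}. Brieskorn \cite{Br} proved the same for $\Q^n$, $n \geq 3$, assuming that the canonical bundle is not ample when $n$ is even. It is natural to ask whether Theorem \ref{t.known} is also a consequence of topology, and in particular whether the manifold underlying $\Lines(\Q^5)$ has a third complex structure of K\"ahler type. Our main result answers both questions.

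\begin{theorem}\label{t.main}
Let $X$ be a compact K\"ahler manifold homeomorphic to $\Lines(\Q^n)$, $n \geq 5$.
\begin{itemize}
\item[(i)] If $n \geq 6$, then $X$ is biholomorphic to $\Lines(\Q^n)$.
\item[(ii)] If $n=5$, then $X$ is biholomorphic to $\Lines(\Q^5)$ or to $\bX$, and both cases occur.
\end{itemize}
\end{theorem}

We give two applications. The first contains Theorem \ref{t.known}, and makes no assumption on the remaining fibers of the family.

\begin{theorem}\label{t.deform}
Let $\sX \to B$ be a proper holomorphic submersion of connected complex manifolds with one fiber biholomorphic to $\Lines(\Q^n)$, $n \geq 5$. Then every K\"ahler fiber is biholomorphic to $\Lines(\Q^n)$, or possibly to $\bX$ if $n=5$.
\end{theorem}

\begin{theorem}\label{t.KE}
A K\"ahler--Einstein manifold homeomorphic to $\Lines(\Q^n)$, $n \geq 5$, is holomorphically isometric, up to scale, to $\Lines(\Q^n)$ with its homogeneous K\"ahler metric.
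\end{theorem}

As in \cite{HK} and \cite{Br}, the Riemann--Roch theorem shows that $X$ is a Fano manifold with the expected index and Hilbert polynomial. For $\BP^n$ and $\Q^n$ the index already determines the manifold. In our case the coindex $n-1$ is unbounded, and we do not know that the ample generator $L$ of $\Pic(X)$ is very ample or even free of base points. Nor can we use the recent classification of contact Fano manifolds (\cite{OAI}, \cite{HLW}), because no contact structure is given on $X$. Instead, we determine the variety of minimal rational tangents (VMRT) of $X$ and apply the following recognition theorems. Here $S(1,3) \subset \BP^5$ is the rational normal scroll of type $(1,3)$.

\begin{theorem}\label{t.recog}
Let $X$ be a Fano manifold of Picard number 1 and let $\sC_x \subset \BP T_xX$ be the VMRT of a minimal dominating family of rational curves at a general point.
\begin{itemize}
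\item[(i)] {\rm (\cite{Mk})} If $\sC_x$ is the Segre variety $\BP^1 \times \Q^{n-4} \subset \BP^{2n-5}$, $n \geq 5$, in a hyperplane of $\BP T_xX$, then $X \cong \Lines(\Q^n)$.
\item[(ii)] {\rm (\cite{HL22})} If $\sC_x$ is $S(1,3) \subset \BP^5$ in a hyperplane of $\BP T_xX$, then $X \cong \bX$.
\item[(iii)] {\rm (\cite{HL21})} If $\sC_x \subset \BP T_xX$ is projectively equivalent to the VMRT at a general point of an odd-symplectic Grassmannian, then $X$ is biregular to that Grassmannian.
\end{itemize}
\end{theorem}

The idea is that $L$ has so many sections that the VMRT must lie on many quadrics, namely, the quadratic terms of the sections vanishing twice at $x$. This relation between lines and quadrics is familiar for embedded manifolds (see \cite{IR}). There are two obstacles. First, many sections might vanish three times at $x$. This does happen on the Grassmannian ${\rm Gr}(3,8)$, which has the dimension and the index of $\Lines(\Q^9)$ and has more sections. Second, the VMRT might be singular or reducible, and a reducible variety can lie on many quadrics for trivial reasons. We overcome both by studying chains of two lines.

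Section \ref{s.cohomology} collects the topological information. In Section \ref{s.chain}, we smooth chains to conics to control the linear spans of the components of the VMRT. The key step is in Section \ref{s.HR}, where the Hodge--Riemann relations are used to show that chains through a point sweep out a large subvariety. This bounds the number of sections vanishing three times. Section \ref{s.quadric} contains the projective geometry we need, and the theorems are proved in Section \ref{s.proof}. The K\"ahler assumption is used from the start, and we prove nothing about non-K\"ahler limits of $\Lines(\Q^n)$.

\section{Cohomology of the space of lines}\label{s.cohomology}

\begin{notation}\label{n.S}
Put $m = n-2 \geq 3$ and $\bS = \Lines(\Q^n)$, so that $\dim \bS = 2m+1$. Let $E$ be the dual of the tautological bundle of rank 2, and write $h = c_1(E)$ and $c = c_2(E)$. Then $H^2(\bS,\Z) = \Z h$ and $c_1(\bS) = (m+1)h$, while $c$ is the class of the submanifold $\Lines(\Q^{n-1}) \subset \bS$. We write $R^j = H^{2j}(\bS, \R)$ and $R = \oplus_j R^j$, and denote the Poincar\'e pairing by $\langle \, , \rangle$. There is no odd cohomology.
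\end{notation}

We use Borel's description \cite{Bo} of the cohomology of $$\bS = {\rm SO}(m+4)/({\rm U}(2) \times {\rm SO}(m)).$$ If $m$ is odd, then $R$ is generated by $h$ and $c$. If $m$ is even, there is one more generator, the Euler class $e \in R^{m/2}$ of the real bundle of rank $m$ complementary to $E$ in a trivial bundle. A reflection of $\Q^n$ sends $e$ to $-e$. The Whitney formulae for the Euler and Pontryagin classes give
\begin{equation}\label{e.euler}
c\, e = 0, \qquad e^2 \equiv \pm (m/2+1)\, c^{m/2} \mod hR.
\end{equation}

\begin{lemma}\label{l.HR}
Consider the nondegenerate symmetric form $\langle \alpha, h \beta \rangle$ on $R^m$.
\begin{itemize}
\item[(i)] If $m \not\equiv 2 \bmod 4$, it is positive definite.
\item[(ii)] If $m \equiv 2 \bmod 4$, it has at most one negative eigenvalue. Moreover, $h: R^{m+2} \to R^{m+3}$ is injective and $R^m = hR^{m-1} + \R e^2$.
\end{itemize}
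\end{lemma}

\begin{proof}
By the Hodge--Riemann relations, the form is definite of sign $(-1)^j$ on the Lefschetz summand coming from the primitive part of $R^j$. This primitive part is isomorphic to $R^j/hR^{j-1}$. By (\ref{e.euler}), the quotient $R/hR$ is spanned by the powers of $c$, together with $e$ if $m$ is even. So a primitive class with $j$ odd can occur only for $j = m/2$, and it is unique up to scale. This proves the statements on the signature.

In (ii), the number $m-1$ is odd and different from $m/2$. Thus $h: R^{m-2} \to R^{m-1}$ is surjective and its dual $h: R^{m+2} \to R^{m+3}$ is injective. The last assertion follows from (\ref{e.euler}).
\end{proof}

Write $P_{2j} = (2j)! \ch_{2j}(T\bS)$, a polynomial in the Pontryagin classes. In K-theory, $T\bS = (m+4) E - E \otimes E^* - \Sym^2 E$. Thus, in terms of the Chern roots $a,b$ of $E$,
\begin{equation}\label{e.P}
P_{2j} = (m+4-4^j)(a^{2j}+b^{2j}) - 2(a-b)^{2j} - (a+b)^{2j}.
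\end{equation}
In particular,
\begin{equation}\label{e.P2}
P_2 = (m-3)h^2 - 2(m-4)c.
\end{equation}

The next proposition follows the method of \cite{HK}.

\begin{proposition}\label{p.fano}
Let $X$ be a compact K\"ahler manifold homeomorphic to $\bS$. Then $\Pic(X)$ is generated by an ample line bundle $L$ with
$$-K_X = (m+1)L, \qquad \dim H^0(X,L) = \binom{m+4}{2}.$$
We can identify the cohomology rings of $X$ and $\bS$ so that $c_1(L) = h$, the orientations agree and $\ch_{2j}(TX) = \ch_{2j}(T\bS)$ for all $j$.
\end{proposition}

\begin{proof}
Since $X$ is simply connected and $b_2 = 1$, it is projective and $\Pic(X) = H^2(X,\Z)$ has an ample generator $L$. Composing the homeomorphism with the complex conjugation of $\bS$ if necessary, we may assume $c_1(L) = h$. The orientations then agree, because $h^{2m+1}$ is positive on both manifolds. The rational Pontryagin classes agree by \cite{No}.

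We claim that $\chi(\sO_X) = 1$. The Hodge decomposition of $X$ defines an action of the circle on $R$ by graded ring automorphisms, and it suffices to show that this action is trivial. It fixes $h$ and $P_2$. If $m \neq 4$, it fixes $c$ by (\ref{e.P2}). For even $m \neq 4$, it then fixes a subspace of codimension at most 1 in $R^{m/2}$, and hence all of $R^{m/2}$. Suppose that $m=4$ and the action is nontrivial. Then some element of the circle acts as $-1$ on the 2-dimensional primitive part of $R^2$, which contains $e$. Write $c = th^2+z$ with $z$ primitive. Here $t>0$ because $c$ is effective on $\bS$. From $(th^2+z)e=0$ we get $(th^2-z)e = 0$. So $h^2e=0$, contradicting the hard Lefschetz theorem. This proves the claim.

By the invariance of $w_2$, we have $c_1(X) = (m+1+2j)h$ for an integer $j$. As the Todd class is $\exp(c_1/2)$ times a polynomial in the Pontryagin classes, $\chi(X, L^k) = \chi(\bS, (\det E)^{k+j})$ for all $k$. The number $\chi(\bS, (\det E)^j)$ is larger than 1 for $j>0$. It is at most 0 for $j<0$, by the Kodaira vanishing theorem and because $\dim \bS$ is odd. Thus $j=0$. It follows that $X$ is Fano and $\dim H^0(X,L) = \dim H^0(\bS, \det E) = \binom{m+4}{2}$.
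\end{proof}

\section{Varieties of minimal rational tangents and chains of two lines}\label{s.chain}

In this section, we use only the following setting.

\begin{setup}\label{setup}
Let $X$ be a Fano manifold of dimension $2m+1 \geq 7$ with $\Pic(X) = \Z L$ and $-K_X = (m+1)L$. Put $h = c_1(L)$ and $V = H^0(X,L)$. Let $V^j_x \subset V$ be the subspace of sections vanishing to order at least $j$ at $x \in X$. Note that every member of $|L|$ is a prime divisor.

A {\em line} is a possibly singular rational curve of $L$-degree 1. A minimal dominating family of rational curves has anticanonical degree at most $2m+2$, and equality would imply $X \cong \BP^{2m+1}$ by \cite{CMS}. So $X$ is covered by lines. Fix an irreducible component $\sK$ of the normalized space of lines whose members cover $X$. It is projective. Let $\rho: \sU \to \sK$ be the universal $\BP^1$-bundle and $\mu: \sU \to X$ the evaluation map, and put $\sK_x = \mu^{-1}(x)$.
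\end{setup}

Recall that the lines which are not free lie in a proper subvariety of $X$, and that $\sK$ and $\mu$ are smooth along free lines. In the following, (i) is from \cite{Ke} and \cite{HM04}, (ii) and (iii) are in Section 1 of \cite{HM99}, and (iv) is in Sections 1 and 2 of \cite{AC}.

\begin{proposition}\label{p.standard}
Let $x \in X$ be a general point.
\begin{itemize}
\item[(i)] $\sK_x$ is smooth of pure dimension $m-1$. The tangent map $\tau_x: \sK_x \to \BP T_xX$ is the normalization of its image $\sC_x$, the VMRT at $x$. We write $H = \tau_x^*\sO(1)$.
\item[(ii)] Along a general member of any component of $\sK_x$, with tangent vector $\alpha$ at $x$, the bundle $TX$ splits as $\sO(2) \oplus \sO(1)^{m-1} \oplus \sO^{m+1}$. The fiber at $x$ of its positive part is the tangent space $\widehat{T}_{\alpha}$ of $\widehat{\sC}_x$ at $\alpha$.
\item[(iii)] Suppose that the linear spans of the VMRT define a distribution $D \neq TX$. Then its Frobenius bracket $\wedge^2 D_x \to T_xX/D_x$ is nonzero, and vanishes on $\alpha \wedge \widehat{T}_{\alpha}$.
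\item[(iv)] Let $\pi: \sY \to \sK_x$ be the induced $\BP^1$-bundle, $\nu: \sY \to X$ the evaluation map and $\sigma \subset \sY$ the section contracted to $x$. Then $\nu^*h = [\sigma] + \pi^*H$,
$$T\sK_x \cong \pi_*\big((\nu^*TX/T^{\pi})(-\sigma)\big), \quad c_1(\sK_x) = \pi_*\nu^* \ch_2(TX) + \frac{m-1}{2}H.$$
\end{itemize}
\end{proposition}

By a {\em span} at $x$ we mean the linear span in $T_xX$ of an irreducible component of $\widehat{\sC}_x$. Since $\sU$ is irreducible, monodromy permutes the components of $\sK_x$ transitively. In particular, all spans have the same dimension.

\begin{lemma}\label{l.jet}
Let $x$ be a general point and let $P \in \Sym^j T^*_xX$ be the term of degree $j \geq 2$ of a section $s \in V^j_x$.
\begin{itemize}
\item[(i)] The section $s$ vanishes to order at least $j-1$ along every member of $\sK_x$, and $P$ vanishes to order at least $j-1$ along $\sC_x$.
\item[(ii)] If $j=2$ and $P$ is singular along a component of $\sC_x$, then $s$ vanishes to order at least $2$ along the lines belonging to that component.
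\end{itemize}
\end{lemma}

\begin{proof}
Let $f: \BP^1 \to X$ be a member of $\sK_x$ with $f(0) = x$. If $s$ vanishes to order $k$ along the line, its $k$-th derivative is a section of $\Sym^k f^*T^*X \otimes \sO(1)$. This is a sum of line bundles of degree at most 1, so a section with a double zero vanishes identically. The $k$-th derivative has a double zero at $0$ when $k \leq j-2$, and also when $k=1$ in (ii). This proves the assertions on $s$. Taking the lowest terms along $f$ of the derivatives of $s$ gives the assertion on $P$.
\end{proof}

\begin{definition}\label{d.chain}
A {\em chain} $(x, C_1, z, C_2, y)$ is a point of
$$\sW := (\sU \times_{\sK} \sU) \times_X (\sU \times_{\sK} \sU),$$
that is, a pair of members of $\sK$ with marked points $x,z \in C_1$ and $z,y \in C_2$. Let $\Theta \subset X \times X$ be the image of $\sW$ under the endpoint map $(x,y)$. The chains of two free lines form a smooth open subset $\sW^o \subset \sW$ of pure dimension $4m+1$, on which each of $x,y,z$ is a submersion.

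A pair $(\sC^1, \sC^2)$ of possibly equal components of the VMRT at a general point $z$ determines a component of $\sW^o$, and all components of $\sW^o$ arise in this way. The {\em defect} of the pair is
$$\delta = \dim (\widehat{T}_{\alpha} \cap \widehat{T}_{\beta}) \ \mbox{ for general } \alpha \in \widehat{\sC}^1, \ \beta \in \widehat{\sC}^2.$$
By Terracini's lemma, $\widehat{\sC}^1 + \widehat{\sC}^2$ has dimension $2m-\delta$.
\end{definition}

The relation between chains and secant varieties in the next lemma goes back to \cite{HKe}.

\begin{lemma}\label{l.dim}
On the component of $\sW^o$ determined by a pair of defect $\delta$, a general fiber of the endpoint map has dimension $\delta$.
\end{lemma}

\begin{proof}
By Proposition \ref{p.standard} (ii), the infinitesimal deformations of $(x,C_1,z)$ fixing $x$ are identified with $\widehat{T}_{\alpha}$ by the displacement of $z$. The same holds for $(z,C_2,y)$ and $\widehat{T}_{\beta}$. So the derivative of the endpoint map at a general chain has kernel $\widehat{T}_{\alpha} \cap \widehat{T}_{\beta}$.
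\end{proof}

\begin{lemma}\label{l.divisor}
Suppose that some pair has defect $0$, and let $U$ be any span at a general point $x$. Then the sections in $V^2_x$ whose quadratic term lies in $\Sym^2 U^{\perp}$ form a space of dimension at most $1$. In particular, $\dim V^3_x \leq 1$.
\end{lemma}

\begin{proof}
Let $U$ be the span of $\widehat{\sC}^1$. By Lemma \ref{l.jet} (ii), such a section vanishes twice along the lines belonging to $\sC^1$. Hence it vanishes on every line meeting one of them. The component of $\sW^o$ of defect 0 dominates $\sU$ by $(x,C_1)$, so it contains general chains starting with a line of $\sC^1$. By Lemma \ref{l.dim}, their endpoints $y$ sweep out a divisor. At most one member of $|L|$ contains this divisor.
\end{proof}

The next proposition replaces the connectedness theorems that one would use for a smooth VMRT. Conics transverse to a distribution also play a central role in \cite{OAI} and \cite{HLW}, in the case of a contact distribution.

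\begin{proposition}\label{p.conic}
Suppose that a pair $(\sC^1,\sC^2)$ has positive defect. Then $\sC^1$ and $\sC^2$ have the same span. If this is the only span, it is the whole tangent space.
\end{proposition}

\begin{proof}
If $\delta = m$, then $\sC^1 = \sC^2$ is a linear subspace, and the last assertion follows from Proposition \ref{p.standard} (iii). So assume $0<\delta<m$.

Let $w = (x,C_1,z,C_2,y)$ be a general chain in the component of $\sW^o$ determined by the pair. For fixed $x$, the point $y$ moves in dimension $2m-\delta>m$, while all the lines through $x$ sweep out a set of dimension at most $m$. So no line joins $x$ to $y$. Choose small neighborhoods $O_x$ of $x$ and $O_y$ of $y$ such that no line meets both, and every line meeting one of them is free. Let $\sB$ be the connected component containing $w$ of the inverse image of $O_x \times O_y$ in $\sW$. This is a complex manifold, proper over $O_x \times O_y$. By Lemma \ref{l.dim}, it is covered by compact curves $\Gamma$ along which both endpoints are fixed.

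Along such a curve, the first lines form a ruled surface with disjoint sections $\sigma_x$ and $\sigma_z$. As $\sigma_x$ is contracted in $X$, the pull-back of $L$ is numerically equivalent to $\sigma_z$. Thus
$$\sigma_z^2 = \lambda, \qquad \sigma_x^2 = -\lambda, \qquad \mbox{where } \lambda := L \cdot \sigma_z.$$
The same holds for the second lines, with the same $\lambda$. We have $\lambda>0$, since otherwise neither line would move.

The points of $\sB$ are unobstructed stable maps without automorphisms. So $\sB$ is an open part of the boundary divisor in the smooth locus of a component $\sM$ of the space of 2-pointed stable maps of genus 0 and degree 2. The normal bundle $N$ of $\sB$ is the tensor product of the two tangent lines at the node. It has degree $2\lambda$ on $\Gamma$. The cotangent line bundle $\Psi$ at the first marked point has degree $\lambda$ on $\Gamma$.

Since $\sB$ is connected, all its first lines belong to one branch of the family of VMRT over $O_x$. Let $\theta$ be a holomorphic 1-form on $O_x$ annihilating the span of this branch. Evaluating $\theta$ on the derivative at the first marked point gives a section of $\Psi$ near $\sB$, which vanishes on $\sB$. If it vanished to a finite order $k \geq 1$, its leading coefficient would be a nonzero section of $\Psi \otimes N^{-k}$ on $\sB$. This is impossible, as this bundle has degree $(1-2k)\lambda<0$ on the curves $\Gamma$. So the section is identically zero.

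Let $\sD \subset TX$ be the Zariski closure of the union of the spans at general points. We have shown that the members of $\sM$ near $w$, and hence all members, are tangent to $\sD$ at the first marked point. Moving this point, we see that the irreducible members near $w$ are tangent to $\sD$ everywhere.

A disc in $\sM$ transverse to $\sB$ at $w$ gives a germ $F: (\C^2,0) \to (X,z)$, where the curves of the family are $uv = t$ in coordinates $(u,v)$. The vectors $\alpha = F_*\partial_u|_0$ and $\beta = F_*\partial_v|_0$ are tangent to $C_1$ and $C_2$. Near $z$, the set $\sD$ is a finite union of subbundles, so $F_*(u\partial_u - v\partial_v)$ takes its values in one of them, say $U$. If a 1-form $\vartheta$ annihilates $U$, then $F^*\vartheta$ annihilates $u\partial_u - v\partial_v$. Hence $F^*\vartheta = g\, {\rm d}(uv)$ for a holomorphic function $g$, and
$$\vartheta(\alpha) = \vartheta(\beta) = 0, \qquad {\rm d}\vartheta(\alpha,\beta) = 0.$$
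As $\alpha \in \widehat{\sC}^1$ and $\beta \in \widehat{\sC}^2$ are general, both components span $U$ and the Frobenius bracket of $U$ vanishes. Now apply Proposition \ref{p.standard} (iii).
\end{proof}

\begin{corollary}\label{c.cases}
At a general point $x$, one of the following holds.
\begin{itemize}
\item[(A)] Every component of $\widehat{\sC}_x$ spans $T_xX$.
\item[(B)] All components span the same hyperplane, and all pairs have defect $0$.
\item[(C)] There are at least three spans, and two components with different spans have defect $0$.
\end{itemize}
\end{corollary}

\begin{proof}
By Proposition \ref{p.conic}, we only have to exclude the case of exactly two spans. In that case, the function field of $\sU$ contains a quadratic extension of that of $X$. It defines a normal double cover of $X$, locally of the form $w^2 = g$ with $g$ reduced. The branch divisor is nonempty since $X$ is simply connected, so it meets a free line. But $\mu$ is smooth along a free line. Near a point of this line on the branch divisor, $\mu^*g$ is then both reduced and a square, a contradiction.
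\end{proof}

\begin{proposition}\label{p.small}
Suppose that $\dim V^3_x \geq 2$ for general $x$ and that all pairs have defect at least $2$. Then $\dim \Theta \leq 4m-1$.
\end{proposition}

\begin{proof}
The image of $\sW^o$ has dimension at most $4m-1$ by Lemma \ref{l.dim}. By symmetry, it remains to bound the part of $\Theta$ with $x$ in a proper subvariety $X' \subset X$.

Let $\widetilde{X}$ be the closure of the graph of the rational map $x \mapsto V^3_x$ to a Grassmannian of subspaces of $V$. Every point $(x,C_1)$ of $\sU$ is a limit of general ones. By Lemma \ref{l.jet} (i) and continuity, there is a point $(x,V') \in \widetilde{X}$ such that all sections in $V'$ vanish twice along $C_1$. They vanish on every line meeting $C_1$. Thus, for each $(x,y) \in \Theta$, the point $y$ lies in the base locus of $V'$ for some $(x,V') \in \widetilde{X}$. This base locus has dimension at most $2m-1$, because $\dim V' \geq 2$. The part of $\widetilde{X}$ over $X'$ has dimension at most $2m$. The bound follows.
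\end{proof}

\section{Topological restrictions on the family of lines}\label{s.HR}

From now on, $X$ is a compact K\"ahler manifold homeomorphic to $\bS$. By Proposition \ref{p.fano}, we are in Setup \ref{setup} and we may identify the cohomology of $X$ with that of $\bS$. Recall that the {\em sectional genus} $g$ of a polarized manifold $(M,H)$ of dimension $p$ is defined by $2g-2 = (K_M + (p-1)H) \cdot H^{p-1}$.

\begin{proposition}\label{p.HR}
If $\dim \Theta \leq 4m-1$, then $m \geq 6$ and every component of $(\sK_x,H)$ has sectional genus $1$.
\end{proposition}

\begin{proof}
In this proof, we replace $\sK$ by a resolution which is an isomorphism over the free lines, and $\sU$ by the pull-back. Let $\mu_1,\mu_2: \sU \times_{\sK} \sU \to X$ be the two evaluation maps. For a class $w \in H^{2k}(\sK,\R)$, define a self-adjoint operator on $R$ by
$$A_w: R^j \to R^{j-m+k}, \qquad A_w(z) = \mu_{2*}(w \cdot \mu_1^*z).$$
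For $z \in R$, put $\bar{z} = \rho_*\mu^*z$. Since $\mu^*h$ has degree 1 on the fibers of $\rho$, the class $\mu^*z - \bar{z}\, \mu^*h$ comes from $\sK$. Hence $\mu_2^*z - \mu_1^*z = \bar{z}\,(\mu_2^*h - \mu_1^*h)$. In terms of commutators with multiplication operators, this says $[z,A_w] = [h, A_{w\bar{z}}]$. Writing $A = A_1$ and $B = A_{\bar{c}}$, we obtain
\begin{equation}\label{e.comm}
[h,B] = [c,A], \qquad [e,B] = [c,A_{\bar{e}}],
\end{equation}
the second identity for even $m$.

The operator $AA$ is given by a homology class of complex dimension $4m+1$ supported on $\Theta$. The operators $AhA$, $AB$ and $BA$ are given by such classes of dimension $4m$. So our assumption implies
\begin{equation}\label{e.zero}
AA = AhA = AB = BA = 0.
\end{equation}
Let $\omega \in R^{2m+1}$ be the class of a point, and let $\ell \in R^{2m}$ satisfy $h\ell = \omega$. By the hard Lefschetz theorem, we can define $\eta, \gamma \in R^m$ by
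$$h\eta = A\omega, \qquad \gamma = A\ell.$$
The class $A\omega = \nu_*[\sY]$ has positive degree by Proposition \ref{p.standard} (iv). The class $\gamma$ is a positive multiple of the cycle swept out by the lines meeting a general complete intersection curve. These lines sweep out a set of dimension $m+1$ by Proposition \ref{p.standard} (ii), so $\gamma$ has positive degree as well. By (\ref{e.zero}),
\begin{equation}\label{e.null}
\langle \gamma, h\gamma \rangle = \langle \gamma, h\eta \rangle = 0.
\end{equation}
Lemma \ref{l.HR} (i) now shows that $m \equiv 2 \bmod 4$. In particular, $m \geq 6$.

We claim that $\langle \eta, h\eta \rangle = 0$. Applying the first identity of (\ref{e.comm}) to $\omega$ gives $hB\omega = hc\eta$. So $B\omega = c\eta$ by Lemma \ref{l.HR} (ii). The classes $h^2$ and $c$ are linearly independent, since $c \neq 0$ vanishes on the submanifold of $\bS$ formed by the lines through a point of $\Q^n$. Thus there is $s \in R^{2m-1}$ with $hs = 0$ and $cs = \omega$. Applying the same identity to $s$ gives $hBs = cAs - h\eta$. Pairing with $\eta$, we get
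$$\langle A\omega, Bs \rangle = \langle B\omega, As \rangle - \langle \eta, h\eta \rangle,$$
and the claim follows from (\ref{e.zero}).

By Lemma \ref{l.HR} (ii), a totally isotropic subspace of $R^m$ has dimension at most 1. So the claim and (\ref{e.null}) give $\eta = t\gamma$, and $t>0$ by comparing degrees. Now apply both identities of (\ref{e.comm}) to $\ell$. Since $c\ell = e\ell = 0$ and $ce=0$, we obtain
$$hB\ell = (1+t)\,c\gamma, \qquad e^2B\ell = 0.$$
By Lemma \ref{l.HR} (ii), write $\gamma = h\gamma' + t'e^2$ with $\gamma' \in R^{m-1}$ and $t' \in \R$. Then
$$0 = \langle \gamma, B\ell \rangle = \langle \gamma', hB\ell \rangle = (1+t)\int_{\bS} c\,h\,\gamma'^2 = (1+t) \int_{\Lines(\Q^{n-1})} h\,\gamma'^2.$$
As $m-1$ is odd, Lemma \ref{l.HR} (i) applies to $\Lines(\Q^{n-1})$ and shows that $\gamma'$ restricts to zero there. Hence $c\gamma' = 0$. It follows that $c\gamma = 0$ and $c \cdot \nu_*[\sY] = 0$.

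Put $\xi = \pi_*\nu^*c \in H^2(\sK_x,\R)$. Since $\nu$ contracts $\sigma$, we have $\nu^*c = \nu^*h \cdot \pi^*\xi$ and $\nu^*h^2 = \nu^*h \cdot \pi^*H$. Thus
$$\int_{\sK_x} \xi H^{m-2} = \int_{\sY} \nu^*(c\,h^{m-2}) = 0.$$
By monodromy, the integral vanishes on each component of $\sK_x$. On the other hand, (\ref{e.P2}) and Proposition \ref{p.standard} (iv) give $K_{\sK_x} + (m-2)H = (m-4)\xi$. So the sectional genus is 1.
\end{proof}

The next proposition explains why an exceptional manifold appears only for $n=5$.

\begin{proposition}\label{p.scroll}
If $m \geq 4$, no component of $(\sK_x,H)$ is a scroll over a curve.
\end{proposition}

\begin{proof}
Otherwise, let $F \cong \BP^{m-2}$ be a fiber of the scroll. It has trivial normal bundle and $H|_F = \sO(1)$. Then $\pi^{-1}(F)$ is the blow-up of $\BP^{m-1}$ at a point, with exceptional divisor $\sigma$. The map $\nu$ descends to $f: \BP^{m-1} \to X$ with $f^*L = \sO(1)$.

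We compute $f^*TX$ in K-theory. Denote by $\zeta$ the class of $\sO(1)$ on $\BP^{m-1}$ or on $F$, and write $f^*TX = 2m+1 + (\zeta-1)G(\zeta)$, where the polynomial $G$ is defined modulo $(\zeta-1)^{m-1}$. Since $\pi_!(\zeta^k(-\sigma)) = \zeta + \cdots + \zeta^k$ for $k \geq 0$, we have $\pi_!(\nu^*TX(-\sigma)) = \zeta G(\zeta)$ on $F$. By Proposition \ref{p.standard} (iv) and freeness, this class equals
$$T\sK_x|_F + \pi_*(T^{\pi}(-\sigma)) = (m-1)\zeta + (1+\zeta).$$
So $G = m + \zeta^{-1}$, and $f^*TX = m\zeta - \zeta^{-1}$ up to a trivial summand. Consequently,
$$f^*P_{2j} = (m-1)\, f^*h^{2j} \ \mbox{ for all } j \geq 1.$$

Write $f^*c = k f^*h^2$ with $k \in \Z$. Comparing with (\ref{e.P2}) gives $(m-4)k = -1$. Thus $m=5$ and $k=-1$. Substituting $a+b=1$ and $ab=-1$ in (\ref{e.P}), we find $f^*P_4 = -100 f^*h^4$ on $\BP^4$. This contradicts $f^*P_4 = 4f^*h^4$.
\end{proof}

\section{Geometry of varieties lying on many quadrics}\label{s.quadric}

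For a cone $Z$ in a vector space $T$, or for its projectivization, let $q(Z,T)$ be the dimension of the space of quadratic forms on $T$ vanishing on $Z$. We recall Castelnuovo's bound, which comes from a general zero-dimensional linear section (see Chapter III of \cite{ACGH}).

\begin{lemma}\label{l.Cast}
Let $Z \subset \BP T$ be an irreducible nondegenerate variety of codimension $k$ and degree $d$. Then $d \geq k+1$ and
$$q(Z,T) \leq \binom{k+2}{2} - \min(d,2k+1) \leq \binom{k+1}{2}.$$
\end{lemma}

The bound $\binom{k+1}{2}$ fails for a union of two linear subspaces. The next lemma shows that it is restored by a third component. The {\em vertex} of an irreducible closed cone $Z \subset T$ is the linear subspace of vectors $v$ with $Z + \C v = Z$. If $v$ is not in the vertex, the image of $Z$ in $T/\C v$ has the same dimension as $Z$.

\begin{lemma}\label{l.three}
Let $Z_1,Z_2,Z_3 \subset T$ be irreducible closed cones of codimension $k \geq 1$ whose union spans $T$. Assume that $Z_i+Z_j$ has codimension at most $1$ for $i \neq j$. Then $q(Z_1 \cup Z_2 \cup Z_3, T) \leq \binom{k+1}{2}$.
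\end{lemma}

\begin{proof}
We use induction on $k$. If $k=1$, the union is a hypersurface of degree at least 2 and the claim is clear. Let $k \geq 2$.

Suppose that one of the cones, say $Z_1$, is not linear, and take a general $v \in Z_1$. Then $v$ is not in the vertex of $Z_1$. Nor is it in the vertex of another $Z_j$, for this would give $Z_1+Z_j = Z_j$. It takes at most $k$ linear conditions for a quadric containing $Z_1$ to be singular at $v$. Such a quadric descends to $T/\C v$, where the closures of the three images satisfy the hypothesis with $k-1$. So the dimension is at most $k + \binom{k}{2} = \binom{k+1}{2}$.

Suppose that all three cones are linear. Let $T' = Z_1+Z_2$ have codimension $\epsilon \in \{0,1\}$ and put $k' = k-\epsilon$. The quadrics on $T'$ containing $Z_1 \cup Z_2$ form the space $N_1 \cdot N_2$ of dimension $k'^2$, where $N_i \subset T'^*$ is the annihilator of $Z_i$. As $Z_i + (Z_3 \cap T')$ has codimension at most 1 in $T'$, the restriction of $N_i$ to $Z_3 \cap T'$ has dimension at least $k'-1$. Restricting further to a general subspace of dimension $k'-1$, we see that $Z_3 \cap T'$ imposes at least $\binom{k'}{2}$ conditions on $N_1 \cdot N_2$. This leaves at most $\binom{k'+1}{2}$ quadrics on $T'$, which settles the case $\epsilon = 0$. If $\epsilon = 1$, then $Z_3 \not\subset T'$, and the quadrics containing $T' \cup Z_3$ add $k$ dimensions. The total is again at most $\binom{k+1}{2}$.
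\end{proof}

When $Z_1 = Z_2$, part (i) of the following lemma is a case of a known bound for the equations of secant varieties (see \cite{CK}).

\begin{lemma}\label{l.cubic}
Let $Z_1,Z_2 \subset T$ be irreducible closed cones, each spanning $T$, such that $Z_1+Z_2$ has codimension at most $2$.
\begin{itemize}
\item[(i)] The cubic forms singular along $Z_1 \cup Z_2$ form a space of dimension at most $4$.
\item[(ii)] No nonzero form of degree $j \geq 4$ vanishes to order $j-1$ along $Z_1 \cup Z_2$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix general points $\alpha,\alpha' \in Z_1$ and let $P$ be a cubic as in (i). The quadric $\partial_{\alpha}P$ contains $Z_2$ and is singular along $T_{\alpha}Z_1$. So it contains the closure $Y_{\alpha}$ of $T_{\alpha}Z_1 + Z_2$. This cone is irreducible, spans $T$, and has codimension at most 2 by Terracini's lemma. By Lemma \ref{l.Cast}, the vanishing of $\partial_{\alpha}P$ imposes at most 3 conditions on $P$.

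If $\partial_{\alpha}P = 0$, then $\partial_{\alpha'}P$ contains $Y_{\alpha'} + \C\alpha$. This has codimension at most 1, since a general point of $Z_1$ lies outside any given proper subspace. So the vanishing of $\partial_{\alpha'}P$ imposes at most one more condition. If both derivatives vanish, then $P$ vanishes on the dense set $Z_1+Z_2+\C\alpha+\C\alpha'$. This proves (i).

For (ii), we may assume $j=4$ by taking derivatives. By (i), the first derivatives of such a quartic span a space of dimension at most 4. So the quartic descends to a quotient of $T$ of dimension at most 4. Choose a basis of this quotient in the image of $Z_1$. In the dual coordinates, the quartic has degree at most 1 in each variable, so it is a multiple of $x_1x_2x_3x_4$. The triple locus of this form is the union of the four axes, which contains no irreducible spanning cone.
\end{proof}

We recall the following results of Fujita, Ionescu and Sommese. See Sections 8, 11 and 12 of \cite{Fu}, and Chapter 7 of \cite{BS}.

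\begin{theorem}\label{t.adj}
Let $(M,H)$ be a polarized manifold of dimension $p \geq 3$, degree $d$ and sectional genus $g$. If $2g-2<d$, then one of the following holds, and $g \geq 2$ in cases (4)--(6).
\begin{itemize}
\item[(1)] $(M,H)$ is $(\BP^p,\sO(1))$ or $(\Q^p,\sO(1))$.
\item[(2)] $(M,H)$ is a scroll over a curve.
\item[(3)] $(M,H)$ is a del Pezzo manifold, so that $g=1$ and $h^0(H) = d+p-1$. If $d \geq 6$, it is $(\BP^1)^3$, the flag threefold $\BP T\BP^2$ or $\BP^2 \times \BP^2$ with $d=6$, the blow-up of $\BP^3$ at a point with $d=7$, or $(\BP^3,\sO(2))$ with $d=8$.
\item[(4)] $M$ is a divisor of relative degree $2$ in a scroll over a smooth curve, and $H$ is the restriction of the tautological line bundle.
\item[(5)] $(M,H)$ is the scroll of an ample vector bundle $\sV$ on a smooth surface $\Sigma$, and $K_{\Sigma} + \det \sV$ is ample.
\item[(6)] $K_M+(p-1)H$ is nef and big, and either $p=3$, or the first reduction of $(M,H)$ is $(\BP^4,\sO(2))$, in which case $g=5$.
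\end{itemize}
\end{theorem}

\begin{proposition}\label{p.class}
Let $Z \subset \BP U$ be an irreducible nondegenerate variety of dimension $m-1 \geq 2$ and codimension $k \leq m$. Assume that its normalization $M$ is smooth, and let $H$ be the pull-back of $\sO(1)$. If $q(Z,U) \geq \binom{k}{2}+3$, then one of the following holds.
\begin{itemize}
\item[(i)] $k=m$, and $Z$ is the Segre variety $\BP^1 \times \Q^{m-2}$ or the surface $S(1,3)$.
\item[(ii)] $k=m$, and $Z$ is the Veronese surface in $\BP^5$, the flag threefold in $\BP^7$ or the Segre variety $\BP^2 \times \BP^3 \subset \BP^{11}$.
\item[(iii)] $m=5$, $k=4$, and $Z$ is the Segre variety $\BP^2 \times \BP^2 \subset \BP^8$.
\item[(iv)] $m \geq 4$ and $(M,H)$ is a scroll over a curve.
\end{itemize}
\end{proposition}

\begin{proof}
Lemma \ref{l.Cast} gives $k \geq 3$ and $d \leq 2k-2$. If $m=3$, then $Z$ is a quartic surface in $\BP^5$, and it is not a cone since $M$ is smooth. By the classification of surfaces of minimal degree \cite{EH}, it is the Veronese surface, $S(1,3)$ or $\BP^1 \times \Q^1$.

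Let $m \geq 4$. On a general curve section of $M$, the bundle $H$ has degree $d$ and at least $k+2$ independent sections. By Clifford's theorem, it is nonspecial. Hence
\begin{equation}\label{e.genus}
g \leq d-k-1 \leq m-3, \qquad d-(2g-2) \geq 6.
\end{equation}
We go through the cases of Theorem \ref{t.adj}. Case (1) is excluded by $k \geq 3$, and case (6) by $g \leq m-3$. Case (2) is (iv). In case (3), we have $6 \leq d \leq 2k-2 \leq 2m-2$. This leaves $d=6$ and $k=4$, which is contained in (i), (ii) or (iii).

In case (4), let the base curve have genus $g_0$, and let the scroll be given by a bundle $\sV$ of rank $m$ and degree $a$. Let $M$ have class $2H+bF$, where $F$ is a fiber. Then
$$d = 2a+b, \qquad g = 2g_0-1+a+b, \qquad 2a+mb \geq 0,$$
the last number being the degree of the discriminant. By (\ref{e.genus}), we have $k \leq a-2g_0$. Thus
$$2k-2 \geq d \geq 2a\Big(1-\frac{1}{m}\Big) \geq 2k\Big(1-\frac{1}{m}\Big) \geq 2k-2.$$
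It follows that $a=k=m$, $g_0=0$ and $b=-2$. A summand $\sO(j)$ of $\sV$ with $j \leq 0$ would give a section of $H$-degree $j$ whose intersection number with $M$ is $2j-2<0$. It would lie in $M$, contradicting the ampleness of $H$. So $\sV = \sO(1)^m$ and $Z = \BP^1 \times \Q^{m-2}$.

In case (5), let $r = m-2$ be the rank of $\sV$ and put $N = \det\sV$. Then $2g-2 = (K_{\Sigma}+N) \cdot N$ and $d = N^2 - c_2(\sV) \leq N^2$. So (\ref{e.genus}) gives
$$2 \leq g \leq r-1, \qquad -K_{\Sigma} \cdot N \geq 6.$$
Every rational curve on $\Sigma$ has $N$-degree at least $r$. If $\Sigma \neq \BP^2$, then $K_{\Sigma} + \frac{2}{r}N$ is nef by the cone theorem, and
$$2r-4 \geq 2g-2 \geq \Big(\frac{r}{2}-1\Big)(-K_{\Sigma} \cdot N) \geq 3r-6.$$
This contradicts $r \geq 3$. Thus $\Sigma = \BP^2$ and $N = \sO(t)$ with $t \geq \max(4,r)$. From $g = \binom{t-1}{2} \leq r-1$ we get $t=r=4$. Then $\sV(-1)$ is trivial on every line, hence trivial. So $M = \BP^2 \times \BP^3$, $d=10$ and $k=6$, as in (ii).
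\end{proof}

\section{Proof of Theorems \ref{t.main}, \ref{t.deform} and \ref{t.KE}}\label{s.proof}

Let $X$ be as in Theorem \ref{t.main}. Fix a general point $x$ and write $T = T_xX$. By Proposition \ref{p.fano},
\begin{equation}\label{e.V2}
\dim V^2_x \geq \binom{m+4}{2} - (2m+2) = \binom{m+2}{2}+3.
\end{equation}
By Lemma \ref{l.jet}, the quadratic terms of these sections vanish on $\sC_x$. We examine the three cases of Corollary \ref{c.cases}.

\begin{proposition}\label{p.A}
Case (A) does not occur.
\end{proposition}

\begin{proof}
Assume (A). Let $Z$ be a component of $\sC_x$, of degree $d$, and let $(M,H)$ be the corresponding component of $\sK_x$, of sectional genus $g$. As $Z$ has codimension $m+1$, Lemma \ref{l.Cast} and (\ref{e.V2}) give $\dim V^3_x \geq 3$.

If $m=3$, then $Z$ is a nondegenerate surface in $\BP^6$, and it is not a cone since $M$ is smooth. By Severi's theorem \cite{Se}, its secant variety has dimension 5. So the pair $(Z,Z)$ has defect 0, contradicting Lemma \ref{l.divisor}. Thus $m \geq 4$.

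We claim that $g \leq 1$. If all pairs have defect at least 2, then Propositions \ref{p.small} and \ref{p.HR} give $m \geq 6$ and $g=1$. If some pair has defect at most 1, then $\dim V^3_x \leq 4$ by Lemmas \ref{l.jet} and \ref{l.cubic}. In this case, (\ref{e.V2}) and Lemma \ref{l.Cast} give
\begin{equation}\label{e.almost}
q(\sC_x,T) \geq \binom{m+2}{2}-1, \qquad d \leq m+3.
\end{equation}
A general curve section of $Z$ spans $\BP^{m+2}$ and has degree at most $m+3$, so $g \leq 1$. This proves the claim.

By Theorem \ref{t.adj} and Proposition \ref{p.scroll}, the pair $(M,H)$ is a del Pezzo manifold. From $h^0(H) \geq 2m+1$ we get $d \geq m+3$, which forces $m=4$. So (\ref{e.almost}) applies, and $Z \subset \BP^8$ is the blow-up of $\BP^3$ at a point, of degree 7. It is cut out by quadrics and $q(Z,T) = 14$. Thus $\sC_x = Z$ by (\ref{e.almost}).

This is the VMRT of the odd-symplectic Grassmannian of isotropic 3-dimensional subspaces of $\C^7$. By Theorem \ref{t.recog} (iii), the manifold $X$ is biregular to it. But a count of torus-fixed points shows that this Grassmannian has Euler number 20, while $\Lines(\Q^6)$ has Euler number 24, a contradiction.
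\end{proof}

\begin{lemma}\label{l.count}
In cases (B) and (C), the cone $\widehat{\sC}_x$ spans a hyperplane $D \subset T$. If $m+k$ denotes the common dimension of the spans, then
$$q(\sC_x,D) \geq \binom{m+1}{2}+3-k.$$
\end{lemma}

\begin{proof}
Fix a span $U$. By Lemma \ref{l.divisor} and (\ref{e.V2}), the quadrics containing $\sC_x$ have an image of dimension at least $\binom{m+2}{2}+2$ in $\Sym^2T^*/\Sym^2U^{\perp}$.

Since some pair has defect 0, the cone $\widehat{\sC}_x$ spans either a hyperplane or $T$. If it spans $T$, we are in case (C), and we can choose three components with distinct spans whose union spans $T$. Then Lemma \ref{l.three} gives $q(\sC_x,T) \leq \binom{m+2}{2}$, a contradiction.

So $\widehat{\sC}_x$ spans a hyperplane $D$, defined by some $\theta \in U^{\perp}$. The image of $\theta \cdot T^*$ modulo $\Sym^2U^{\perp}$ has dimension $m+k$. Hence $q(\sC_x,D) \geq \binom{m+2}{2}+2-(m+k)$, which is the stated bound.
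\end{proof}

\begin{proposition}\label{p.C}
Case (C) does not occur.
\end{proposition}

\begin{proof}
Let $Z_1,Z_2,Z_3 \subset D$ be components of $\widehat{\sC}_x$ with distinct spans $U_1,U_2,U_3$ of dimension $m+k$. Then $k<m$. We claim that
\begin{equation}\label{e.union}
q(U_1 \cup Z_2 \cup Z_3, D) \leq k(m-k) + \binom{m-k+1}{2} = \binom{m+1}{2} - \binom{k+1}{2}.
\end{equation}
Take a general subspace $N \subset U_1$ of dimension $k$. As $U_1$ has codimension $m-k$ in $D$, it takes at most $k(m-k)$ conditions for a quadric containing $U_1$ to descend to $D/N$. Since the pairs $(Z_i,Z_j)$, $i \neq j$, have defect 0, a general tangent space of $Z_2$ or $Z_3$ meets $U_1$ in dimension $k$, and so meets $N$ only in $0$. Therefore the images of $U_1$, $Z_2$ and $Z_3$ in $D/N$ all have codimension $m-k$, and their pairwise sums are dense. Lemma \ref{l.three} gives (\ref{e.union}).

Subtracting (\ref{e.union}) from the bound of Lemma \ref{l.count}, we obtain
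$$q(Z_1,U_1) \geq \binom{k+1}{2}+3-k = \binom{k}{2}+3.$$
Since $k<m$, Propositions \ref{p.class} and \ref{p.scroll} leave only the case $m=5$, $k=4$, where $Z_1$ is the cone over $\BP^2 \times \BP^2$ and $q(Z_1,U_1) = 9$. Then the $U_i$ are three distinct hyperplanes of $D$, so no nonzero quadric on $D$ contains $U_1 \cup Z_2 \cup Z_3$. Hence $q(\sC_x,D) \leq 9$, whereas Lemma \ref{l.count} gives $q(\sC_x,D) \geq 14$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
By Propositions \ref{p.A} and \ref{p.C}, we are in case (B). Lemma \ref{l.count} with $k=m$ gives
$$q(\sC_x,D) \geq \binom{m}{2}+3.$$
Apply Proposition \ref{p.class} to a component $Z \subset \BP D$ of $\sC_x$. Its case (iii) is excluded by $k=m$, and (iv) by Proposition \ref{p.scroll}. The secant variety of $Z$ is all of $\BP D$, because $(Z,Z)$ has defect 0. This excludes (ii), where the secant variety consists of matrices of rank at most 2. So $Z$ is $\BP^1 \times \Q^{m-2}$, or $m=3$ and $Z$ is $S(1,3)$.

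In both cases, $Z$ is cut out by quadrics and $q(Z,D) = \binom{m}{2}+3$. Hence every quadric containing $Z$ contains $\sC_x$, and $\sC_x = Z$. By Theorem \ref{t.recog} (i) and (ii), either $X \cong \Lines(\Q^n)$, or $n=5$ and $X \cong \bX$. Conversely, $\bX$ is diffeomorphic to $\Lines(\Q^5)$ by the smooth family of \cite{PP}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.deform}]
All fibers are diffeomorphic by Ehresmann's theorem, so Theorem \ref{t.main} applies to each K\"ahler fiber.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.KE}]
The automorphism group of $\bX$ is not reductive \cite{Pa}, so $\bX$ has no K\"ahler--Einstein metric by \cite{Ma}. By Theorem \ref{t.main}, the complex manifold is $\Lines(\Q^n)$. Its K\"ahler--Einstein metric is unique up to scale and automorphisms by \cite{BM}.
\end{proof}

\end{document}
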